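\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\sur}{\mathrm{sur}}
\newcommand{\Val}{\mathrm{Val}}
\newcommand{\tO}{\tilde{O}}

\title{Two-Variable Constraints in Nearly Linear Time\\ and Generalized Flows in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Negative-weight shortest paths is the problem of solving difference constraints $x_v\le x_u+w$. Haeupler, Jiang and Saranurak solved it deterministically in nearly linear time using \emph{path covers}. We show that nearly linear time suffices for \emph{arbitrary convex constraints on two variables}. Given $m$ such constraints on variables in $[0,1]$, our deterministic algorithm either reports infeasibility or satisfies all of them to accuracy $\eps$, in $\tO(m)\cdot\log^4(1/\eps)$ time. This covers linear systems with two variables per inequality and deterministic Markov decision processes.

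We also solve the corresponding flow problem, \emph{generalized maximum flow}, deterministically in $m^{1+o(1)}\cdot\mathrm{polylog}(W/\eps)$ time. Here $\eps$ is the additive error, and $W$ bounds the capacities, the demands, the gains and the inverse gains. The algorithm makes $O(\log^2(mW/\eps))$ ordinary minimum-cost flow computations.

To our knowledge, the best previous high-accuracy bound for these linear problems was $\tO(m+n^{1.5})\cdot\mathrm{polylog}(W/\eps)$, by a randomized algorithm.
\end{abstract}

\section{Introduction}

In the \emph{two variables per inequality} (2VPI) problem, we are given $m$ inequalities $ax_i+bx_j\le c$ on $n$ variables, and the goal is to satisfy all of them. When $a=1$ and $b=-1$ this is the negative-weight shortest path problem: a solution is a feasible potential, and the only obstruction is a negative cycle. General coefficients put a multiplicative \emph{gain} on every edge. In the corresponding flow problem, \emph{generalized maximum flow}, one unit entering an edge $e$ becomes $\gamma_e$ units when it leaves.

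Without gains, both problems are now solved almost optimally. Bernstein, Nanongkai and Wulff-Nilsen \cite{BNW} gave a randomized nearly linear time algorithm for negative-weight shortest paths. It was sped up in \cite{BCF} and made deterministic by Haeupler, Jiang and Saranurak \cite{HJS} and, independently, by Li \cite{Li}. Minimum-cost flow takes $m^{1+o(1)}$ time \cite{CKL}, also deterministically \cite{BCK}.

With gains, a polynomial gap has remained. The exact combinatorial algorithms for 2VPI \cite{AS,Meg,CM,HN,Kar}, for deterministic Markov decision processes \cite{MTZ}, and for generalized flow \cite{GPT,Veg,OV} all have running time bounds of at least $mn$. Interior point methods solve generalized flow problems, whose duals are 2VPI programs, to high accuracy. Up to factors polylogarithmic in the input range and the accuracy, their running time went from $m^{3/2}$ for lossy networks \cite{DS} to $m\sqrt n$ \cite{LS}, and recently to $m+n^{1.5}$ \cite{JKLS}. On sparse graphs all three bounds are $n^{1.5}$.

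\paragraph{Our results.}
We close this gap for both problems. The first theorem does not even need the constraints to be linear.

\begin{theorem}[Two-variable feasibility]\label{thm:main}
Consider $m$ constraints on $x\in[0,1]^n$. Each has the form $(x_i,x_j)\in K$ for a closed convex set $K\subseteq[0,1]^2$, given by an oracle that tells whether an axis-parallel rectangle meets $K$. There is a deterministic algorithm that, given $\eps\in(0,1/2]$, either correctly reports that there is no solution, or returns $x\in[0,1]^n$ such that every constrained pair $(x_i,x_j)$ is within $\ell_\infty$-distance $\eps$ of its set $K$. It uses $O(m\log^{14}n\,\log^4(n/\eps))$ time and oracle calls.
\end{theorem}

For a linear inequality the oracle takes constant time. So a 2VPI system whose coefficients and variables are bounded by $W$ is solved to additive error $\eps$ in $\tO(m\log^4(W/\eps))$ time. We did not try to reduce the logarithmic factors.

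\begin{corollary}[Deterministic MDPs]\label{cor:mdp}
Consider a deterministic Markov decision process with $n$ states and $m$ actions, where each action has a reward in $[0,1]$ and its own discount factor in $[0,1-1/H]$. A policy that is $\eps$-optimal from every state can be computed deterministically in $\tO(m\log^4(H/\eps))$ time.
\end{corollary}

A generalized flow network has capacities $\mu_e\in[0,W]$, gains $\gamma_e\in[1/W,W]$, demands $d_v\in[-W,W]$ and a sink $\star$. A \emph{flow} is a vector $f$ with $0\le f_e\le\mu_e$. Its \emph{balance} at $v$ is
\[
b_v(f)=\sum_{e\text{ into }v}\gamma_ef_e-\sum_{e\text{ out of }v}f_e-d_v .
\]
We use the standard form of the problem \cite{Veg,OV}: maximize $b_\star(f)$ subject to $b_v(f)\ge0$ for all $v\ne\star$. Sources are vertices with negative demand. Gains above $1$ and flow-generating cycles are allowed.

\begin{theorem}[Generalized maximum flow]\label{thm:flow}
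Let $\eps\in(0,1]$ and $L=\log(mW/\eps)$. There is a deterministic algorithm that either correctly reports that the instance is infeasible, or returns a flow $f$ with $b_v(f)\ge-\eps$ for all $v\neq\star$. If the instance is feasible, then also $b_\star(f)\ge\mathrm{OPT}-\eps$. The algorithm solves $O(L^2)$ ordinary minimum-cost flow instances with $O(m)$ edges and $O(L)$-bit integer data, and it runs in $m^{1+o(1)}\cdot\mathrm{poly}(L)$ time.
\end{theorem}

These are high-accuracy results, like those of \cite{DS,LS,JKLS}. An exact solution can require $\Omega(n)$ bits per variable, and we do not improve the exact or strongly polynomial bounds. We also do not solve generalized \emph{minimum-cost} flow, which \cite{JKLS} handles.

\paragraph{The Obstacle: Edge Lengths Depend on the Solution.}
The constraint $x_v\ge\gamma x_u-c$ acts like an edge of length $(1-\gamma)x_u+c$, which depends on the unknown $x_u$. If we freeze these lengths at a guess, the resulting graph can have negative cycles even though the system is feasible. Such a cycle does not end the computation, as it would for shortest paths. It only says that the guess is wrong somewhere along the cycle.

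\paragraph{Localizing Negative Cycles with Path Covers.}
We rescale the variables so that only logarithmically many guesses are needed, each for the whole graph at once. For one guess, we take a path cover \cite{HJS} of the frozen graph. Its strongly connected components have small diameter. A negative cycle in a component therefore shows that the guess is too low at \emph{every} vertex of that component, so the component can be discarded. The rest of the cover has no negative cycle and still contains every path that matters for this guess.

\paragraph{Flows: Narrow Price Ranges.}
After taking logarithms, complementary slackness for generalized flow is a system of difference constraints. An ordinary minimum-cost flow computation maintains it exactly but gets flow conservation wrong. We show that if every vertex price is confined to a range of ratio $e^{1/5}$, then the error shrinks by a constant factor in each iteration. Logarithmically many such ranges lead to the optimum.

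\paragraph{Related works.}
Our outer loop for Theorem~\ref{thm:main} follows Goldberg's scaling scheme \cite{Gol}, and our restricted systems are modeled on the restricted instances of \cite{BCF}. Combining a path cover with potentials inside its components comes from \cite{HJS}. The reduction to monotone constraints by doubling the variables is classical in the linear case \cite{HMNT}.

The link between gains and logarithmic costs is also classical \cite{Tru}. The work closest to Theorem~\ref{thm:flow} is by Goldberg, Plotkin and Tardos \cite{GPT}. One of their algorithms repeatedly solves a minimum-cost flow problem with logarithmic costs in a relabeled network, and they prove a polynomial bound on the number of iterations. What we add is the restriction to narrow ranges and the resulting polylogarithmic bound. Lemma~\ref{lem:prox} is a multiplicative version of a standard argument for steepest descent on $L^\natural$-convex functions \cite{Mur}.

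In a different direction, shortest paths with real weights and no gains can now be computed in randomized almost-linear time \cite{HLLZ}, and generalized minimum-cost flow has a strongly polynomial algorithm \cite{DKNOV}.

\section{Overview}

We sketch the proof of Theorem~\ref{thm:main} for monotone constraints, in which a larger $x_u$ can only force a larger $x_v$.

\paragraph{Rescaling.}
We maintain vectors $P\le Q$ that enclose the solutions and that both satisfy the constraints up to a tolerance $\eta$. Measure each variable on its own scale, so that roughly $P_v$ becomes $0$ and $Q_v$ becomes $1$. By convexity, the segment from the all-zeros vector to the all-ones vector is feasible up to the tolerance. So each relaxed constraint now reads $t_v\ge F_e(t_u)$, where $F_e$ is convex and $F_e(t)\le t$. No edge amplifies any more, whatever the original coefficients were.

To lower the tolerance by a $1/C$ fraction, we need a vector in which each $t_v$ exceeds what its incoming edges force by some amount $\tau_v$. We call this excess the \emph{surplus}. A true solution has surplus $C\tau_v$, and we may take $C$ polylogarithmic. Our vector must also stay below every true solution, so that it can become the next $P$.

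\paragraph{One height at a time.}
Surplus is a concave function of $t$. It is therefore enough to find logarithmically many vectors, all with nonnegative surplus, such that each vertex has large surplus in \emph{one} of them. We then return their average.

We build one vector for each power of two $h$. It is responsible for the vertices whose true value is about $h$. The loss $t-F_e(t)$ is concave and nonnegative, so for $t$ near $h$ it equals a fixed length $w_e$ up to a constant factor. The slack $C$ absorbs that factor.

\paragraph{Short walks.}
We now have a shortest path instance in which edges cost $w_e$ and vertices pay a bonus proportional to $\tau_v$. Along any walk, the true solution collects far larger bonuses. A profitable walk that ends at a vertex of true value $O(h)$ must therefore have small total bonus, and hence small length. So it appears in the path cover. It also avoids the components that contain a negative cycle, because those lie well above $h$. Shortest paths in the rest of the cover then give the vector we need.

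\section{Preliminaries}

Graphs are directed, may have loops and parallel edges, and have no isolated vertices, so $n\le 2m$. The notation $\tO(\cdot)$ hides factors polylogarithmic in $n$. Arithmetic on $O(\log(nW/\eps))$-bit numbers takes unit time, and all input numbers have this size. We write $a^+=\max\{a,0\}$ and $a^-=\max\{-a,0\}$. For vectors, $\le$, $\wedge$ and $\vee$ act coordinatewise. SCC stands for strongly connected component.

\paragraph{Known algorithms.}
We use the following three deterministic algorithms.

\begin{theorem}[Path covers \cite{HJS}]\label{thm:cover}
Given a graph $G$ with nonnegative integer lengths and $d\ge0$, one can compute in $O(m\log^4n)$ time a graph $G'$ of size $O(m)$ and a map $\pi:V(G')\to V(G)$ with these properties.
\begin{enumerate}
\item The map $\pi$ sends each edge of $G'$ to an edge of $G$ of the same length.
\item Every simple path of length at most $d$ in $G$ is the image of a path in $G'$, called its \emph{lift}.
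\item Every SCC of $G'$ has diameter at most $\lambda d$, where $\lambda=O(\log^6n)$.
\end{enumerate}
\end{theorem}

We take $\lambda$ to be a power of two.

\begin{theorem}[Negative weights \cite{HJS}]\label{thm:sssp}
In a graph with integer lengths in $[-W,W]$, one can compute single-source distances or find a negative cycle in $O(m\log^8n\log(nW))$ time.
\end{theorem}

\begin{theorem}[Minimum-cost flow \cite{BCK}]\label{thm:mcf}
If capacities, demands and costs are integers of absolute value at most $W$, an optimal flow can be computed in $m^{1+o(1)}\log^2W$ time.
\end{theorem}

\paragraph{Two basic facts.}
The first is the usual extension of Dijkstra's algorithm to nonlinear edges (compare \cite{Knu}). Both are proved in Appendix~\ref{app}.

\begin{lemma}[Label setting]\label{lem:dijkstra}
Suppose each vertex has an initial label and each edge $e=(u,v)$ has a map $\Phi_e$. Suppose we are given $\phi$ such that $\Phi_e(a)-\phi_v\le a-\phi_u$ for all $e=(u,v)$ and all $a$. With $O(m\log n)$ time and one evaluation per edge, we can compute labels $a_v$ that are at least the initial ones and satisfy $a_v\ge\Phi_e(a_u)$ for all edges. Each vertex whose label strictly increased has a \emph{parent edge} $e=(u,v)$ with $a_v=\Phi_e(a_u)$, and the parent edges form a forest.
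\end{lemma}

\begin{lemma}\label{lem:concave}
Let $\Lambda:[0,1]\to[0,\infty)$ be concave and let $0<h\le1/4$. Then $\Lambda(t)\ge\Lambda(h)/2$ for $h\le t\le2h$, and $\Lambda(t)\le8\Lambda(h)$ for $0\le t\le\min\{8h,1\}$.
\end{lemma}

\section{Restricted Systems via Path Covers}

\subsection{Definitions and the Main Theorem}

Fix a power of two $\ell\ge\max\{2,\log_2n\}$, and let
\[
\xi=\frac{2^{-\ell}}{32\lambda},\qquad B=32\lambda+16,\qquad C=4\ell(B+1).
\]

\begin{definition}[Restricted systems]
A \emph{restricted system} is a graph $G=(V,E)$ with the following data. Each edge has a convex nondecreasing function $F_e:[0,1]\to[0,1]$ with $F_e(t)\le t$. Each vertex has a power of two $\tau_v\in[2^{-\ell},1]$. We can evaluate $\tilde F_e(t)$, which is $F_e(t)$ rounded down to a multiple of $\xi$, whenever $t$ is a multiple of $\xi$.
\end{definition}

\begin{definition}[Surplus and witnesses]
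The \emph{surplus} of $t\in[0,1]^V$ at $v$ is
\[
\sur_t(v)=t_v-\max\bigl(\{0\}\cup\{F_e(t_u): e=(u,v)\in E\}\bigr).
\]
A \emph{witness} is a vector $t^*\in[0,1]^V$ with $\sur_{t^*}(v)\ge C\tau_v$ for all $v$.
\end{definition}

Note that $\sur_t(v)$ is concave in $t$, and that the zero vector has surplus $0$.

\begin{theorem}\label{thm:restricted}
There is a deterministic algorithm that, given a restricted system that has a witness, returns $t\in[0,1]^V$ such that $\sur_t(v)\ge\tau_v$ for all $v$, and $t\le t^*$ for every witness $t^*$. It uses $O(m\ell^2\log^8n)$ time and $O(m\ell)$ evaluations.
\end{theorem}

\subsection{The Algorithm}

Give each vertex the \emph{bonus} $\beta_v=2\ell\tau_v$. A vertex of a path cover has the bonus of its image. We keep a set $U$ of \emph{unserved} vertices, initially $V$. There is one round for each $h=2^{-\ell},2^{-\ell+1},\dots,1/4$, in this order.

\paragraph{The round at height $h$.}
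\begin{enumerate}
\item \textbf{(Freeze the lengths.)} Let $w_e$ be $(h-\tilde F_e(h)-\xi)^+/2$, rounded down to a multiple of $\xi$.

\item \textbf{(Cover.)} Let $d=h/(8\lambda)$, which is a multiple of $\xi$. Drop loops, keep the shortest of any parallel edges, and apply Theorem~\ref{thm:cover} with lengths $w$ and parameter $d$, in units of $\xi$. Call an SCC of $G'$ \emph{bad} if it contains a cycle whose total bonus exceeds its total length. Delete the bad SCCs and call the result $G''$.

\item \textbf{(Collect bonuses.)} Apply Lemma~\ref{lem:dijkstra} to $G''$, with initial labels $\min\{h/4,\beta_v\}$ and maps
\[
\Phi_e(a)=\min\{h/4,\ a-w_e+\beta_v\}\qquad\text{for }e=(u,v).
\]
For $v\in V$, let $g(v)$ be the maximum of $\min\{h/4,\beta_v\}$ and the labels of all copies of $v$ in $G''$.

\item \textbf{(Propagate.)} Apply Lemma~\ref{lem:dijkstra} to $G$, with maps $\tilde F_e$ and $\phi=0$. The initial label is $h+g(v)$ for $v\in U$ and $0$ otherwise. Call the resulting vector $z^h$.

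\item \textbf{(Serve.)} Remove from $U$ every $v$ with
$z^h_v\ge\beta_v+\max(\{0\}\cup\{\tilde F_e(z^h_u):e=(u,v)\in E\})$.
\end{enumerate}
After the last round, return $t=\frac1\ell\sum_hz^h$.

To find the bad SCCs, run Theorem~\ref{thm:sssp} on each SCC with the lengths $w_e-\beta_v$ for $e=(u,v)$. Under these lengths $G''$ has no negative cycle. One more call gives the distances in $G''$ from a new source joined to all vertices by edges of length $0$. Their negatives satisfy $\phi_v\ge\phi_u-w_e+\beta_v$, which is the potential needed in Step~3.

\subsection{Correctness}

Fix any witness $t^*$ and let $y=t^*/2$. Then $y\le1/2$. By concavity,
\[
\sur_y(v)\ge C\tau_v/2=(B+1)\beta_v\qquad\text{for all }v.
\]
Fix also a round $h$. Let $\hat y_v=\min\{y_v,8h\}$, and call $v$ \emph{low} if $y_v<4h$. We will show that every low vertex of $U$ is served in this round.

The loss $\Lambda_e(t)=t-F_e(t)$ is concave and nonnegative, and Step~1 ensures that $2w_e\le\Lambda_e(h)\le2w_e+3\xi$. So Lemma~\ref{lem:concave} gives
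\begin{equation}\label{eq:under}
F_e(t)\le t-w_e\qquad\text{for }h\le t\le2h .
\end{equation}

\begin{lemma}\label{lem:compare}
If $\hat y_v<8h$, then $\hat y_v\ge B\beta_v$, and $\hat y_v\ge\hat y_u-16w_e+B\beta_v$ for every edge $e=(u,v)$. In particular, $\hat y_v\ge\hat y_u-16w_e$ for every edge $e=(u,v)$ of $G$.
\end{lemma}
\begin{proof}
Suppose $\hat y_v<8h$. Then $\hat y_v=y_v\ge\sur_y(v)\ge B\beta_v$. By Lemma~\ref{lem:concave}, $\Lambda_e(\hat y_u)\le16w_e+24\xi\le16w_e+\beta_v$. Since $F_e$ is nondecreasing,
\[
y_v\ge F_e(\hat y_u)+(B+1)\beta_v\ge\hat y_u-16w_e+B\beta_v .
\]
The last claim is trivial when $\hat y_v=8h$.
\end{proof}

\paragraph{Runs.}
Consider a walk $v_0,\dots,v_k$ in $G$ with edges $e_1,\dots,e_k$. Define
\[
g_0=\min\{h/4,\beta_{v_0}\},\qquad g_i=\min\{h/4,\ g_{i-1}-w_{e_i}+\beta_{v_i}\}.
\]
The walk is a \emph{run} if $g_{i-1}\ge w_{e_i}$ for all $i\ge1$. Its \emph{value} is $g_k$.

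Every $g(v)$ is the value of a run that ends at $v$. To see this, follow the parent edges of Step~3 and apply $\pi$. A parent edge $e=(u,v)$ raises a label strictly above $\min\{h/4,\beta_v\}$, which forces $a_u>w_e$.

\begin{lemma}[Runs to low vertices are short]\label{lem:short}
A run that ends at a low vertex has total bonus less than $d$ and length less than $d$. Moreover, all its $g_i$ are less than $h/4$.
\end{lemma}
\begin{proof}
Let $S_i=\beta_{v_0}+\dots+\beta_{v_i}$. We claim that
\[
\hat y_{v_i}-16g_i\ \ge\ \min\{4h,\ 32\lambda S_i\}\qquad\text{for all }i.
\]
If $\hat y_{v_i}=8h$, this holds because $g_i\le h/4$. Otherwise we apply Lemma~\ref{lem:compare}. For $i=0$ it gives $\hat y_{v_0}-16g_0\ge(B-16)\beta_{v_0}=32\lambda\beta_{v_0}$. For $i>0$, together with $g_i\le g_{i-1}-w_{e_i}+\beta_{v_i}$, it gives
\[
\hat y_{v_i}-16g_i\ \ge\ \hat y_{v_{i-1}}-16g_{i-1}+32\lambda\beta_{v_i}.
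\]
The claim follows by induction.

Since $v_k$ is low and $g_k\ge0$, we get $32\lambda S_k<4h$, that is, $S_k<d$. Then $g_i\le S_i<h/4$ for all $i$. So no minimum is attained by $h/4$, and $g_k$ equals $S_k$ minus the length of the run. As $g_k\ge0$, the length is at most $S_k$.
\end{proof}

\begin{lemma}[The best run is found]\label{lem:best}
If $v$ is low, then $g(v)$ is the maximum value of a run ending at $v$.
\end{lemma}
\begin{proof}
Bonuses are positive, so by Lemma~\ref{lem:short} only finitely many runs end at $v$. Let $\omega$ be one of maximum value. The recurrence for $g_i$ is monotone: a larger value at one vertex keeps the remaining steps legal and does not decrease the later values.

First, $\omega$ is a simple path. Suppose $v_i=v_j$ with $i<j$. If $g_j\ge g_i$, we can repeat the closed subwalk any number of times. This gives runs to $v$ of unbounded total bonus, contradicting Lemma~\ref{lem:short}. If $g_j<g_i$, we can delete the closed subwalk. The new run never reaches the cap $h/4$, again by Lemma~\ref{lem:short}, so its value is strictly larger. This contradicts the choice of $\omega$. For the same reason, $\omega$ uses a shortest edge from each set of parallel edges.

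Since $\omega$ has length less than $d$, it has a lift in $G'$. Suppose the lift meets a bad SCC. Take a cycle in that SCC whose bonus exceeds its length, and project it to $G$. If all its vertices had $\hat y<8h$, then summing Lemma~\ref{lem:compare} around it would give
\[
0\ge-16\cdot(\text{length})+B\cdot(\text{bonus})>0 .
\]
So some vertex on it has $\hat y=8h$. From that vertex we can reach $\omega$ by a walk of length at most $\lambda d$, and then reach $v$ along $\omega$. By Lemma~\ref{lem:compare},
\[
\hat y_v\ge8h-16(\lambda+1)d\ge4h .
\]
This is impossible because $v$ is low.

So the lift lies in $G''$. By induction along the lift, the label of its $i$-th vertex is at least $g_i$. Hence $g(v)$ is at least the value of $\omega$. It cannot be larger, since it is itself the value of a run.
\end{proof}

\begin{lemma}[Low vertices are served]\label{lem:serve}
Every low vertex $v\in U$ is removed from $U$ in Step~5.
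\end{lemma}
\begin{proof}
Write $z=z^h$. All entries of $z$ are at most $5h/4$. Lemma~\ref{lem:short}, applied to the one-vertex run, gives $\beta_v<h/4$. So $z_v\ge h+g(v)\ge h+\beta_v$. It remains to show that $z_v\ge F_e(z_u)+\beta_v$ for each edge $e=(u,v)$ with $F_e(z_u)>h$.

Follow the parent edges of Step~4 back from $u$. This gives a path $u_0,\dots,u_k=u$ whose first vertex has its initial label. Labels do not increase along the path, and $z_u\ge F_e(z_u)>h$. So all these labels lie in $(h,5h/4]$. In particular $u_0\in U$ and $z_{u_0}=h+g(u_0)$. By \eqref{eq:under}, the label drops by at least the length $w$ on each edge of the path.

Take a run of value $g(u_0)$ that ends at $u_0$, and extend it along this path. By induction every step is legal, and the value at $u_i$ is at least $z_{u_i}-h$. The cap does not interfere, since $z_{u_i}-h\le h/4$.

Now extend the run by $e$. This is legal, because \eqref{eq:under} gives $z_u-h-w_e\ge F_e(z_u)-h>0$. The new run ends at the low vertex $v$, so it does not reach the cap. Its value is therefore at least $F_e(z_u)-h+\beta_v$. By Lemma~\ref{lem:best}, $z_v\ge h+g(v)\ge F_e(z_u)+\beta_v$.
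\end{proof}

\paragraph{The returned vector.}
We claim that at the start of round $h$, every $v\in U$ has $y_v\ge2h$. In the first round this holds because $y_v\ge(B+1)\beta_v\ge2\cdot2^{-\ell}$. In later rounds it follows from Lemma~\ref{lem:serve} for the previous round. In the last round every vertex is low, since $y\le1/2$. So every vertex is served in some round.

The initial labels of Step~4 are at most $5h/4\le y_v$ on $U$, and they are $0$ elsewhere. Along a parent edge, $z^h_u\le y_u$ implies $z^h_v\le F_e(y_u)\le y_v$. Hence $z^h\le y$ for every $h$, and so $t\le t^*$. The algorithm does not depend on the choice of $t^*$, so this holds for every witness.

Each $z^h$ has surplus at least $-\xi$ everywhere. In the round that serves $v$, the surplus at $v$ is at least $\beta_v-\xi$. The output is the average of the $\ell-1$ vectors $z^h$ and the zero vector. By concavity,
\[
\sur_t(v)\ge\frac{\beta_v-\ell\xi}{\ell}=2\tau_v-\xi\ge\tau_v .
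\]

\subsection{Time Complexity}

In units of $\xi$, all lengths and bonuses are integers of size $2^{O(\ell)}$. A round builds one path cover, runs Theorem~\ref{thm:sssp} on graphs of total size $O(m)$, and applies Lemma~\ref{lem:dijkstra} twice. This takes $O(m\ell\log^8n)$ time and $O(m)$ evaluations. There are fewer than $\ell$ rounds, which completes the proof of Theorem~\ref{thm:restricted}.

\section{Deterministic Two-Variable Feasibility}

\begin{definition}[Monotone systems]
A \emph{monotone system} is a graph with a closed convex set $K_e\subseteq\mathbb R^2$ on each edge, given by a membership oracle. Each $K_e$ is closed under decreasing the first coordinate and under increasing the second. A \emph{solution} is a vector $x\in[0,1]^V$ with $(x_u,x_v)\in K_e$ for every edge $e=(u,v)$.
\end{definition}

\begin{theorem}\label{thm:monotone}
There is a deterministic algorithm that, given a monotone system that has a solution, returns $P\in[0,1]^V$ such that $(P_u-\eps,P_v+\eps)\in K_e$ for every edge $e=(u,v)$, and $P\le x$ for every solution $x$. It uses $O(m\log^{14}n\,\log^4(n/\eps))$ time and oracle calls.
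\end{theorem}

\subsection{An Algorithm for Monotone Systems}

Choose a power of two $\ell=\Theta(\log(n/\eps))$ large enough that $\zeta:=2^{-\ell}\le\eps/(8C)$. This is possible because $C=O(\ell\log^6n)$. The \emph{grid} is the set of multiples of $\zeta$.

Replace each $K_e$ by $\{(a,b):(a,b+\zeta)\in K_e\}$. Rounding an original solution down to the grid gives a solution of the new system. We work with the new system until the end of the proof.

\begin{definition}[Brackets]
A \emph{bracket} consists of grid vectors $P,Q\in[0,1]^V$ and a grid number $\eta\in(0,1]$ such that:
\begin{enumerate}
\item $P\le x\le Q$ for every solution $x$ on the grid; and
\item $(P_u-\eta,P_v)\in K_e$ and $(Q_u,Q_v+\eta)\in K_e$ for every edge $e=(u,v)$.
\end{enumerate}
\end{definition}

\paragraph{The first bracket.}
Let $P_v$ be the least grid point in $[0,1]$ with $(0,P_v)\in K_e$ for all edges $e$ entering $v$. Let $Q_u$ be the greatest grid point in $[0,1]$ with $(Q_u,1)\in K_e$ for all edges $e$ leaving $u$. Both are found by binary search. By monotonicity of the sets $K_e$, the triple $(P,Q,1)$ is a bracket.

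\paragraph{Shrinking the tolerance.}
\begin{lemma}\label{lem:phase}
Given a bracket with $\eta>\eps$, we can compute a bracket $(P',Q',\eta')$ with $\eta'\le(1-\frac1{8C})\eta$, using $O(m\ell^2\log^8n)$ time and oracle calls.
\end{lemma}
\begin{proof}
Let $\Delta$ be $\eta/(4C)$ rounded down to the grid. Then $\Delta\ge\eta/(8C)$ and $\Delta\ge\zeta$. Let $\eta'=\eta-\Delta$ and $s_v=Q_v-P_v+\eta\in[\eta,2]$. For $e=(u,v)$ and $t\in[0,1]$, define
\[
F_e(t)=\min\bigl\{t'\ge0:\ (P_u-\eta+ts_u,\ P_v+t's_v)\in K_e\bigr\}.
\]
The second bracket condition says that the pairs $(t,t')=(0,0)$ and $(1,1)$ give points of $K_e$. By convexity so does every pair $(t,t)$, and hence $F_e(t)\le t$. The function $F_e$ is convex because $K_e$ is convex, and it is nondecreasing because $K_e$ is monotone. Binary search evaluates $\tilde F_e$ with $O(\ell)$ oracle calls.

Let $\tau_v$ be $2\Delta/s_v$ rounded up to a power of two. Then $2^{-\ell}\le\tau_v\le\eta/(Cs_v)\le1$, so we have a restricted system.

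Every grid solution $x$ gives a witness. Put $t^*_v=(x_v-P_v+\eta)/s_v\in[0,1]$. Then $P_u-\eta+t^*_us_u=x_u$, so $F_e(t^*_u)\le(x_v-P_v)/s_v$. The right side is nonnegative, and therefore $\sur_{t^*}(v)\ge\eta/s_v\ge C\tau_v$.

Apply Theorem~\ref{thm:restricted} to get $t$, and set $a_v=P_v-\eta+t_vs_v$. Since $t\le t^*$, we have $a\le x$ for every grid solution $x$. Let $P'_v$ be the least grid point that is at least $P_v$ and satisfies $(a_u,P'_v)\in K_e$ for all edges $e=(u,v)$ entering $v$. The grid point $x_v$ satisfies these conditions, so $P'\le x$. Moreover,
\[
P'_v\ \le\ P_v+s_v\bigl(t_v-\sur_t(v)\bigr)+\zeta\ \le\ a_v+\eta-2\Delta+\zeta\ \le\ a_v+\eta' .
\]
Thus $P'_u-\eta'\le a_u$, and so $(P'_u-\eta',P'_v)\in K_e$ for every edge.

To get $Q'$, substitute $1-x$ for $x$ and reverse all edges. The set on the reversed edge is $\{(a,b):(1-b,1-a)\in K_e\}$. This is a monotone system with bracket $(1-Q,1-P,\eta)$. The construction above, applied to it, yields $1-Q'$.
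\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:monotone}]
After $O(C\log(1/\eps))=O(\ell^2\log^6n)$ applications of Lemma~\ref{lem:phase}, we have $\eta\le\eps$. Then $(P_u-\eta,P_v+\zeta)$ lies in the original set $K_e$, and so does $(P_u-\eps,P_v+\eps)$. The vector $P$ is below the rounding of every original solution, and hence below the solution itself. The total cost is $O(m\ell^4\log^{14}n)$, and all numbers have $O(\ell)$ bits.
\end{proof}

\subsection{General Constraints and Markov Decision Processes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give each variable $i$ two \emph{literals} $i$ and $\bar i$. Write $x^i=x_i$ and $x^{\bar i}=1-x_i$. For a constraint $K$, and for each ordered pair $(p,q)$ consisting of a literal of each of its two variables, create an edge $(p,q)$ with the set
\[
\{(a,b):\text{ some point }x\in K\text{ has }x^p\ge a\text{ and }x^q\le b\}.
\]
This is a monotone system with $8m$ edges, and a membership query is one rectangle query.

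Suppose the original system has a solution. Its literal values solve the monotone system, so Theorem~\ref{thm:monotone} returns a vector $P$. Output $X_i=(P_i+1-P_{\bar i})/2$. Then $X^p=(P_p+1-P_{\bar p})/2$ for every literal $p$.

Fix a constraint $K$ on $(i,j)$, a literal $p$ of $i$, and a literal $q$ of $j$. The edges $(p,q)$ and $(\bar q,\bar p)$ give points $x,x'\in K$ with
\[
x^p\ge P_p-\eps,\qquad x^q\le P_q+\eps,\qquad x'^{\,p}\ge1-P_{\bar p}-\eps,\qquad x'^{\,q}\le1-P_{\bar q}+\eps .
\]
Their midpoint lies in $K$ and in the quadrant $\{x^p\ge X^p-\eps,\ x^q\le X^q+\eps\}$.

Let $S$ be the square of radius $\eps$ around $(X_i,X_j)$. The four choices of $(p,q)$ give the four quadrants that contain $S$ and share a corner with it. If $K$ missed $S$, some linear function would be strictly larger on all of $K$ than on $S$. On one of the four quadrants, this function has the same maximum as on $S$. That quadrant would then miss $K$, a contradiction. So $K$ meets $S$.

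If we do not know that a solution exists, we run the algorithm up to its time bound and check the output with one oracle call per constraint. Any failure proves that there is no solution.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mdp}]
Let $(TV)_v$ be the maximum of $r+\gamma V_u$ over the actions at state $v$, where the action has reward $r$, discount $\gamma$ and successor $u$. The optimal values $V^*\in[0,H]^n$ are the fixed point of $T$. So $V^*/H$ solves the monotone system with the constraints $x_v\ge r/H+\gamma x_u$.

Apply Theorem~\ref{thm:monotone} with accuracy $\eps'=\eps/(2H^3)$, and let $V=HP$. Then $V\le V^*$ and $TV\le V+2H\eps'$. For $c=2H^2\eps'$ it follows that $T(V+c)\le V+c$, and hence $V^*\le V+c$.

At each state choose an action that attains $TV$. It satisfies $r+\gamma V^*_u\ge(TV)_v\ge V^*_v-c$. Summing the discounted errors, this policy loses at most $cH=\eps$ from every state.
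\end{proof}

\section{Generalized Maximum Flow}

\subsection{Prices and Boxes}

We may assume $W\ge2$. Let
\[
M=5mW^2,\qquad \rho=e^{1/10},\qquad N=\lceil10\ln(4M/\eps)\rceil,\qquad X=\rho^N .
\]
Every flow has $\sum_v|b_v(f)|\le M$. For positive \emph{prices} $x\in\mathbb R^V$ and a box $J$ of price vectors, define
\[
\Val_J(f)=\min_{x\in J}\ x^\top b(f),\qquad
D(x)=\max_f\ x^\top b(f)=\sum_{e=(u,v)}\mu_e(\gamma_ex_v-x_u)^+-d^\top x .
\]
Clearly $\Val_J(f)\le D(x)$ for every flow $f$ and every $x\in J$. Let $J_k$ be the box given by $x_\star=1$ and $x_v\in[\rho^{-k},\rho^k]$ for $v\ne\star$. Then
\[
\Val_{J_N}(f)=b_\star(f)+\sum_{v\ne\star}\bigl(b_v(f)^+/X-X\,b_v(f)^-\bigr).
\]

\paragraph{It suffices to maximize $\Val_{J_N}$ to within $\eps/2$.}
If the instance is feasible, such a flow has $\Val_{J_N}(f)\ge\mathrm{OPT}-\eps/2$, and $\mathrm{OPT}\ge-M$. Since $X\ge4M/\eps$, it follows that $b_\star(f)\ge\mathrm{OPT}-\eps$ and $\sum_{v\neq\star}b_v(f)^-\le3M/X\le\eps$. So if the flow we find has $b_v(f)<-\eps$ for some $v\ne\star$, we may report infeasibility.

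\paragraph{Rounding the gains.}
Choose $\zeta=2^{-O(L)}$ such that $1/10$ is a multiple of $\zeta$ and $\zeta\le\eps/(8MX)$. Change each gain by a factor within $e^{\pm\zeta}$ so that $\ln\gamma_e$ is a multiple of $\zeta$. This changes $\Val_{J_N}(f)$ by at most $\zeta MX\le\eps/8$ for every flow, and the bound $\sum_v|b_v(f)|\le M$ still holds. From now on we use the rounded gains, and we maximize $\Val_{J_N}$ to within $\eps/4$. Exponentials are evaluated to $O(L)$ bits when they are needed.

\subsection{An Algorithm for Narrow Boxes}

Let $\theta=1/5$. Call a box $J=\prod_v[e^{p_v},e^{q_v}]\subseteq[1/X,X]^V$ \emph{narrow} if all $p_v$ and $q_v$ are multiples of $\zeta$ and $q_v-p_v\le\theta$.

\begin{lemma}\label{lem:narrow}
Let $J$ be narrow and let $\alpha=2^{-O(L)}$. With $O(L)$ minimum-cost flow computations on $O(L)$-bit integers, we can find a flow $f$ and prices $x\in J$ with $D(x)-\Val_J(f)\le\alpha$. Every $\ln x_v$ is a multiple of $\zeta$.
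\end{lemma}

\begin{proof}
We maintain a flow $f$ and a vector $z$ of multiples of $\zeta$ with $p\le z\le q$. Write $x_v=e^{z_v}$, and for $e=(u,v)$ write $c_e=z_u-z_v-\ln\gamma_e$. Then $\gamma_ex_v/x_u=e^{-c_e}$. The invariant is exact complementary slackness:
\begin{equation}\label{eq:cs}
c_e>0\ \Rightarrow\ f_e=0,\qquad\qquad c_e<0\ \Rightarrow\ f_e=\mu_e .
\end{equation}
We start with $z=p$ and any flow that satisfies \eqref{eq:cs}. Progress is measured by
\[
\Gamma=\sum_vx_v\Bigl((z_v-p_v)\,b_v(f)^++(q_v-z_v)\,b_v(f)^-\Bigr),
\]
which is at most $XM$ initially. By \eqref{eq:cs} we have $D(x)=x^\top b(f)$. Hence
\begin{equation}\label{eq:gap}
D(x)-\Val_J(f)=\sum_v\Bigl((x_v-e^{p_v})\,b_v(f)^++(e^{q_v}-x_v)\,b_v(f)^-\Bigr)\le e^\theta\,\Gamma .
\end{equation}

\paragraph{One iteration.}
We measure flow by its value at the current prices, and we ignore the gains that remain. The variable $g_e$ stands for $x_u$ times the change in $f_e$. Solve
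\begin{equation}\label{eq:model}
\text{minimize}\quad\sum_ec_eg_e+\sum_v\Bigl((z_v-p_v)\,\hat b_v^{\,+}+(q_v-z_v)\,\hat b_v^{\,-}\Bigr),
\end{equation}
subject to
\[
-x_uf_e\le g_e\le x_u(\mu_e-f_e),\qquad
\hat b_v=x_vb_v(f)+\sum_{e\text{ into }v}g_e-\sum_{e\text{ out of }v}g_e .
\]
This is an ordinary minimum-cost flow problem. To see this, add a root, and join each $v$ to it by an edge of cost $z_v-p_v$ towards the root and an edge of cost $q_v-z_v$ away from it. Give these edges capacities too large to be reached.

All costs are multiples of $\zeta$. To make the other data integral, fix $\delta=2^{-O(L)}$. Replace each bound on $g_e$, and each term $x_vb_v(f)$, by a multiple of $\delta$ that lies between it and zero and differs from it by at most $2\delta$.

Theorem~\ref{thm:mcf} gives an optimal $g$. Theorem~\ref{thm:sssp}, run on the residual graph, gives optimal potentials that are multiples of $\zeta$. Normalize them to vanish at the root, and subtract them from $z$, with the sign chosen so that the reduced costs become $c'_e=z'_u-z'_v-\ln\gamma_e$. The optimality conditions then say the following about the resulting vector $z'$:
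\begin{enumerate}
\item $p\le z'\le q$;
\item if $c'_e>0$ then $g_e$ is at its lower bound, and if $c'_e<0$ then $g_e$ is at its upper bound;
\item if $\hat b_v>0$ then $z'_v=p_v$, and if $\hat b_v<0$ then $z'_v=q_v$.
\end{enumerate}
Set $f'_e=0$ if $c'_e>0$, and $f'_e=\mu_e$ if $c'_e<0$. If $c'_e=0$, let $f'_e$ be $f_e+g_e/x_u$, rounded within $[0,\mu_e]$ to precision $\delta/X$. Then $(f',z')$ satisfies \eqref{eq:cs}, and $|x_u(f'_e-f_e)-g_e|\le2\delta$ for every edge.

\paragraph{The conservation error.}
By \eqref{eq:cs}, every term $c_eg_e$ of \eqref{eq:model} is nonnegative, and so are the vertex terms. The choice $g=0$ is feasible and costs at most $\Gamma$. Therefore
\[
\sum_e|c_eg_e|\le\Gamma .
\]
Next, $|c_e|\le2\theta$ whenever $g_e\ne0$. Indeed, if $g_e>0$, then $c_e\ge0$ by \eqref{eq:cs} and $c'_e\le0$ by the second condition, while $|c'_e-c_e|\le2\theta$. The case $g_e<0$ is symmetric.

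A change of value $g_e$ at the tail of $e$ has value $e^{-c_e}g_e$ at its head. So
\[
x_vb_v(f')=\hat b_v+\mathrm{err}_v,
\]
where $\mathrm{err}_v$ equals $\sum_{e\text{ into }v}(e^{-c_e}-1)g_e$ plus rounding errors. As $e^{-c_e}\le2WX^2$ on every edge, the rounding errors total at most $R\delta$ for some $R=O(mWX^2)$. Using $|e^{-c}-1|\le e^{2\theta}|c|$ for $|c|\le2\theta$, we get
\[
\sum_v|\mathrm{err}_v|\le e^{2\theta}\,\Gamma+R\delta .
\]

\paragraph{Progress.}
By the third condition, $(z'_v-p_v)\hat b_v^{\,+}+(q_v-z'_v)\hat b_v^{\,-}=0$. Both coefficients lie in $[0,\theta]$, and the price of $v$ grows by a factor of at most $e^\theta$. So $v$ contributes at most $\theta e^\theta|\mathrm{err}_v|$ to the new measure $\Gamma'$. Since $\theta e^{3\theta}<1/2$,
\[
\Gamma'\le\Gamma/2+R\delta .
\]
Take $\delta\le\alpha/(6R)$. After $O(L)$ iterations we have $\Gamma\le3R\delta\le\alpha/2$, and \eqref{eq:gap} finishes the proof.
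\end{proof}

\subsection{Widening the Box}

The function $D$ is homogeneous: $D(cx)=cD(x)$ for $c>0$. It is also submodular:
\[
D(x\wedge y)+D(x\vee y)\le D(x)+D(y).
\]
This holds because each edge term is a convex function of the difference $\gamma_ex_v-x_u$, and the remaining term is linear. Let $D_k$ be the minimum of $D$ on $J_k$.

\begin{lemma}\label{lem:prox}
Suppose $x\in J_k$ has $D(x)\le D_k+\kappa$. Then $J_{k+1}\cap[x/\rho,\rho x]$ contains a point $y''$ with $D(y'')\le D_{k+1}+3\kappa$.
\end{lemma}
\begin{proof}
Let $y$ minimize $D$ on $J_{k+1}$. Put $y'=y\wedge\rho x$ and $y''=y'\vee(x/\rho)$. Both lie in $J_{k+1}$, and $y''\in[x/\rho,\rho x]$.

The point $(y/\rho)\vee x$ lies in $J_k$, so $D(y\vee\rho x)\ge\rho D_k$. By submodularity,
\[
D(y')\le D(y)+\rho D(x)-\rho D_k\le D_{k+1}+\rho\kappa .
\]
The point $\rho y'\wedge x$ also lies in $J_k$, so $D(y'\wedge(x/\rho))\ge D_k/\rho$. In the same way, $D(y'')\le D(y')+\kappa/\rho$. Finally, $\rho+1/\rho\le3$.
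\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flow}]
Let $\alpha=\eps/(100\cdot3^NX^2)$. Since $N=O(L)$, we have $\alpha=2^{-O(L)}$. Start from the all-ones vector $x^0$, the only point of $J_0$.

For $k=0,\dots,N-1$, the box $J_{k+1}\cap[x^k/\rho,\rho x^k]$ is narrow. Apply Lemma~\ref{lem:narrow} to it, and let $x^{k+1}$ be the returned prices. They minimize $D$ on that box to within $\alpha$. By Lemma~\ref{lem:prox}, the error $\kappa_k=D(x^k)-D_k$ satisfies $\kappa_{k+1}\le3\kappa_k+\alpha$. As $\kappa_0=0$, we get $\kappa_N+\alpha\le3^N\alpha$.

It remains to recover a flow. Let $x=x^N$, and apply Lemma~\ref{lem:narrow} once more, to $J=J_N\cap[x/\rho,\rho x]$. The returned flow $f$ satisfies
\[
y^\top b(f)\ge D_N-\alpha\quad\text{for all }y\in J,\qquad\text{while}\qquad x^\top b(f)\le D(x)=D_N+\kappa_N .
\]
For any $y\in J_N$, the point $x+(y-x)/(11X^2)$ lies in $J$. Comparing it with $x\in J$ and using linearity,
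\[
y^\top b(f)\ \ge\ D_N-\alpha-11X^2(\kappa_N+\alpha)\ \ge\ D_N-\eps/4 .
\]
So $\Val_{J_N}(f)\ge D_N-\eps/4$. No flow has value above $D_N$, so $f$ maximizes $\Val_{J_N}$ to within $\eps/4$, as required.

We used Lemma~\ref{lem:narrow} $N+1=O(L)$ times. This makes $O(L^2)$ calls to Theorems~\ref{thm:mcf} and~\ref{thm:sssp}, each on a graph with $O(m)$ edges and $O(L)$-bit integers. The remaining work takes $m\cdot\mathrm{poly}(L)$ time.
\end{proof}

\appendix
\section{Basic Subroutines}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:dijkstra}]
Keep the vertices in a heap with keys $a_v-\phi_v$. Repeatedly extract a vertex $u$ of maximum key. For each edge $e=(u,v)$ with $\Phi_e(a_u)>a_v$, set $a_v=\Phi_e(a_u)$ and make $e$ the parent edge of $v$.

By assumption, the new key of $v$ is at most the key of $u$. So the extracted keys are nonincreasing, and no label changes after its vertex is extracted. All edge inequalities therefore hold at the end. The tail of a parent edge is extracted before its head, so the parent edges form a forest.
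\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:concave}]
For $0<a\le b<1$, concavity and nonnegativity give
\[
\Lambda(a)\ge\frac ab\,\Lambda(b)\qquad\text{and}\qquad\Lambda(b)\ge\frac{1-b}{1-a}\,\Lambda(a).
\]
The first inequality also holds for $b=1$, and the second also holds for $a=0$.

For $h\le t\le2h\le1/2$, the second inequality gives $\Lambda(t)\ge\Lambda(h)/2$. For $h\le t\le\min\{8h,1\}$, the first gives $\Lambda(t)\le8\Lambda(h)$. For $t\le h$, the second gives $\Lambda(t)\le\frac43\Lambda(h)$.
\end{proof}

\end{document}
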